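\documentclass[a4paper,12pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=1in,vmargin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\K}{\mathcal K}
\newcommand{\de}{\mathrm d}
\newcommand{\un}{\mathbf 1}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{\bf Langevin processes reflected on each other:\\ freezing and temperature of the\\ randomly forced inelastic gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study $N$ particles on a circle, driven by independent white noises and colliding with elasticity coefficient $c<1$. When two such particles collapse on each other, the noise separates them again. We show that this resurrection disappears in a large gas. Although each particle receives energy at a fixed rate, a gas started at rest stays at rest as $N\to\infty$ if and only if $N(1-c)\to\infty$. In this regime we obtain the hydrodynamic limit of the forced gas for all times: the noise leaves no trace and the motion is sticky. We also prove that the gas has no finite temperature in the thermodynamic limit. At unit density, its long-time temperature is at least of order $(\log N)^{1/3}$, and it is $o(N^{2/3})$. The main step shows that the injected energy is dissipated at the very place and velocity where it is injected. It rests on a rigidity property of singular measures for the Kolmogorov operator.
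\end{abstract}

\noindent{\bf Key words.} Langevin process, second order reflection, driven granular gas, hydrodynamic limit, sticky particles, hypoellipticity.

\medskip
\noindent{\bf A.M.S. classification.} 60K35, 60H10, 82C22, 35H10.

\section{Introduction}

Take $N$ particles of equal mass on the circle $\T=\R/\Z$, each pushed by its own white noise of strength $\sigma>0$. Between collisions, the position of a particle is a Langevin process, that is an integrated Brownian motion. A collision conserves momentum and multiplies the relative velocity by $-c$, where $c\in[0,1)$ is the elasticity coefficient. Number the particles and their periodic images on the line from left to right. The equations of motion read
$$(SOR_N)\quad\left\{\begin{array}{l}
\displaystyle x_i(t)=x_i(0)+\int_0^tv_i(s)\,\de s,\qquad x_i(t)\le x_{i+1}(t),\\[3mm]
v_i(t)=v_i(0)+\sigma B_i(t)+p_{i-1}(t)-p_i(t),\\[2mm]
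\displaystyle p_i(t)=\frac{1+c}2\sum_{0<s\le t}(v_i-v_{i+1})(s-)\,\un_{x_i(s)=x_{i+1}(s)},
\end{array}\right.$$
where $B_1,\dots,B_N$ are independent Brownian motions and $p_i$ is the impulse transmitted from particle $i$ to particle $i+1$. This is the driven granular gas of Williams and MacKintosh \cite{WM}.

For $N=2$, the gap between the particles is locally a Langevin process reflected on a partially elastic boundary. Cornell, Swift and Bray \cite{CSB} discovered that its bounces accumulate in a finite time when $c<\exp(-\pi/\sqrt3)$, and argued that the motion then comes to rest. Jacob \cite{J1,J2} proved that the process is on the contrary ``resurrected'' by the noise, in a way that is unique in law. The case $c=0$ is due to Bertoin \cite{Bertoin}. Thus a pair of particles never stays stuck. The physical interest of the model lies however in large systems, and the two-body theory leaves the basic questions open. Is a large cluster resurrected too? What is the macroscopic motion of the forced gas? Does it settle at a finite temperature?

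The available answers are numerical or formal, or start from a kinetic equation. An equation of state relating the temperature to the density and the noise was proposed in \cite{WM}. Kinetic models such as \cite{BCCP} give, at unit density, a temperature of order $(\sigma^2/(1-c))^{2/3}$, whatever the size of the system. Linearized fluctuating hydrodynamics \cite{NETP} predicts a velocity spectrum in $k^{-2}$, which in dimension one would make the temperature proportional to the size. Without forcing, Ben-Naim, Chen, Doolen and Redner \cite{BCDR} conjectured that the gas behaves at large scales like sticky particles, and Jabin and Rey \cite{JR} derived pressureless gas dynamics from the inelastic Boltzmann equation. We know of no rigorous macroscopic result for the forced particle system.

\medskip
We address the three questions, with $\sigma$ fixed. First, a gas started at rest remains at rest in the limit $N\to\infty$ if and only if $N(1-c)\to\infty$. In particular, for any fixed $c<1$, however close to $1$, a large cluster is not resurrected (Theorem~\ref{th1}). Second, in this regime the forced gas converges for all times to a deterministic sticky motion (Theorem~\ref{th2}). Third, at unit density the long-time temperature diverges at least like $(\log N)^{1/3}$ and is $o(N^{2/3})$ (Theorem~\ref{th3} and Corollary~\ref{cor}). This excludes both a bounded temperature and a temperature proportional to the size. We do not determine its exact order.

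From \cite{JR} we borrow the kinetic formulation of the collisions, and the idea of obtaining an Oleinik inequality from a functional of pairs of particles. That method relies on the decay of convex functions of the velocity, and the noise destroys this decay at leading order. Moreover, scale invariance allows a cluster to expand like $t^{3/2}$, as it does for $N=2$. We therefore have to exclude that the injected energy travels up to the macroscopic scale. We show that the limiting phase space distribution is a singular measure, and that hypoellipticity then forces the collisions to cancel the noise locally. This step adapts the blow-up method of De Philippis and Rindler \cite{DPR}; see \cite{DGMV} for that method in Carnot groups.

In the Preliminaries we define solutions and collect the balance laws. Section~\ref{sec3} proves the Oleinik inequality for the forced gas. The three theorems are stated and proved in Section~\ref{sec4}.

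\section{Preliminaries}

Throughout, $\sigma>0$ is fixed, $N\ge2$, and we write $\lambda=N(1-c)$. To avoid the separate question of continuing the motion after a collapse, we allow the regularization of \cite{BCDR}: collisions slower than a threshold $u\ge0$ are elastic. The threshold may be arbitrarily small, or zero.

\begin{definition}
A \emph{solution} is a family of adapted c\`adl\`ag processes $(x_i,v_i,p_i)_{i\in\Z}$, on a filtered space carrying a Brownian motion $(B_1,\dots,B_N)$, with the following properties.
\begin{enumerate}
\item We have $x_{i+N}=x_i+1$, and $v_i$, $p_i$, $B_i$ are $N$-periodic in $i$. The first two lines of $(SOR_N)$ hold, and $\E v_i(0)^2<\infty$.
\item Each $p_i$ starts from $0$, is nondecreasing, and is the sum of its jumps. No two of $p_1,\dots,p_N$ jump at the same time.
\item The process $p_i$ jumps only when $x_i=x_{i+1}$ and $w:=v_i(t-)-v_{i+1}(t-)>0$. The jump is $(1+c_w)w/2$, where $c_w=c$ if $w>u$ and $c_w=1$ if $w\le u$.
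\end{enumerate}
\end{definition}

We call \emph{collisions} the jumps of $p_1,\dots,p_N$, and write $\sum_{\le t}$ for a sum over the collisions up to time $t$. There may be infinitely many of them.

We identify the sequences $(x_i)$, $(v_i)$, $(B_i)$ with step functions $X,V,B$ of a mass variable $m\in\R$, by $X(t,m)=x_{\lceil Nm\rceil}(t)$, and so on. The symbols $\la\cdot,\cdot\ra$ and $\|\cdot\|$ refer to $L^2(0,1)$. We define the mean velocity, the \emph{temperature}, its expectation, and the mean impulse by
$$\bar v=\la V,1\ra,\qquad\Theta=\|V-\bar v\|^2,\qquad e(t)=\E\Theta(t),\qquad\bar p=\frac1{N^2}\sum_{i=1}^Np_i.$$
A superscript $N$ is added when needed. Since a collision transmits at least $w/2$,
\begin{equation}\label{sumw}
N^{-2}\textstyle\sum_{\le t}w\le2\bar p(t).
\end{equation}

\begin{lemma}\label{balance}
Write $E_t=\E\|V(0)\|^2+\sigma^2t$. For any solution and $0\le s\le t$,
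\begin{gather}
\E\|V(t)\|^2+\frac1{2N}\E\sum_{\le t}(1-c_w^2)w^2\le E_t,\qquad\E\sup_{r\le t}\|V(r)\|^2\le CE_t,\label{energy}\\
e(t)\le e(s)+\sigma^2(t-s),\label{growth}\\
\E\bar p(t)\le\int_0^te(r)\,\de r+\sqrt{e(0)}+\sqrt{e(t)},\label{virial}\\
N^{-2}\,\E\sum_{\le t}w^2\le\frac{2E_t}\lambda+2u\,\E\bar p(t).\label{slow}
\end{gather}
\end{lemma}

\begin{proof}
A collision lowers $\sum_{i=1}^Nv_i^2$ by $(1-c_w^2)w^2/2$ and does not change $\bar v$. So \eqref{energy} and \eqref{growth} follow from It\^o's formula, localization and the Burkholder inequality.

For the virial inequality \eqref{virial}, let $\xi_i$ be the periodic sequence $x_i-i/N$ minus its mean. Then $|\xi_i|\le1$ and $\dot\xi_i=v_i-\bar v$. When $p_i$ jumps, we have $\xi_{i+1}-\xi_i=-1/N$. Hence
$$\la\xi,V\ra(t)-\la\xi,V\ra(0)=\int_0^t\Theta\,\de r+\sigma\int_0^t\la\xi,\de B\ra-\bar p(t).$$
As $|\la\xi,V\ra|\le\sqrt\Theta$, this gives \eqref{virial}. For \eqref{slow}, use \eqref{energy} for the collisions with $w>u$, and $w^2\le uw$ together with \eqref{sumw} for the others.
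\end{proof}

For $u>0$ and $c>0$, a solution exists for all times, provided the particles start from distinct positions or at rest. Indeed, let labelled particles move freely and pass through each other. When two of them meet at a relative speed $w>u$, move each velocity by $(1-c)w/2$ towards the other. By the energy balance this happens finitely often in a bounded time. At positive times, meetings are almost surely binary, not simultaneous, and transversal, because free motion is $C^1$ with bounded densities (Bulinskaya's lemma, see \cite[Chapters 1 and 6]{AW}). Ranking the particles then gives a solution. If some particles start at rest from a common point, elastic collisions accumulate at time $0$, and their impulses are summable by \eqref{virial} applied on $[s,t]$, $s\downarrow0$. For $u=0$ we make no claim of existence, and our results apply to any solution.

\medskip
We next write the kinetic formulation. Consider a collision with incoming velocities $b+w$ and $b$, and put $\varepsilon=(1-c_w)/2$. The outgoing velocities are $b+\varepsilon w$ and $b+w-\varepsilon w$. For $\psi\in C^2(\R)$, the sum of the two values of $\psi$ therefore changes by
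\begin{equation}\label{kappa}
-\int_\R\psi''(z)\kappa(z)\,\de z,\qquad\text{where}\quad\kappa(z)=\big(\min(\varepsilon w,\ z-b,\ b+w-z)\big)_+.
\end{equation}
Define the empirical measure and the \emph{dissipation measure} by
$$\mu^N_t=\frac1N\sum_{i=1}^N\delta_{(x_i(t),v_i(t))},\qquad D^N=\frac1N\sum_{\text{collisions}}\delta_{(r,x)}\otimes\kappa(z)\,\de z,$$
where $(r,x)\in\R_+\times\T$ is the time and place of the collision. Since $\int\kappa=(1-c_w^2)w^2/4$, the mass of $D^N$ up to time $t$ has expectation at most $E_t/2$. For $\psi\in C_c^\infty(\T\times\R)$, It\^o's formula gives
\begin{equation}\label{kinetic}
\mu^N_t(\psi)=\mu^N_0(\psi)+\int_0^t\mu^N_r\Big(v\partial_x\psi+\frac{\sigma^2}2\partial_v^2\psi\Big)\de r-\int_{r\le t}\partial_v^2\psi\,\de D^N+M^N_\psi(t),
\end{equation}
where $M^N_\psi$ is a martingale with bracket at most $\sigma^2t\|\partial_v\psi\|_\infty^2/N$.

\section{The Oleinik inequality for the forced gas}\label{sec3}

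In this section we consider a sequence of solutions, indexed by $N$, which satisfies
$$(H)\qquad\lambda_N\to\infty,\qquad u_N\to0,\qquad\sup_N\E\|V^N(0)\|^2<\infty.$$
By Lemma~\ref{balance}, the left-hand side of \eqref{slow} then tends to $0$ for each $t$. Let $\K$ be the set of nondecreasing functions $Y$ on $\R$ such that $Y(m+1)=Y(m)+1$. It is a closed convex subset of $L^2(0,1)$, and $X^N(t)\in\K$.

\begin{proposition}\label{oleinik}
Under $(H)$, for every $t>0$,
$$\E\,\dist\big(X^N(t)-tV^N(t),\,\K\big)^2\longrightarrow0.$$
\end{proposition}

In words, two parts of the gas at distance $y$ cannot move apart faster than $y/t$. This is false for a fixed number of particles. The proof takes the rest of the section.

\subsection{A functional that counts inversions}

Write $y_{ij}=x_j-x_i$ and $w_{ij}=v_j-v_i$. A sum over $i<j$ runs over $1\le i\le N$ and all integers $j>i$. For $\alpha>0$, let $\varphi_\alpha$ be the convex function which vanishes on $(-\infty,\alpha]$ and has second derivative $\varphi_\alpha''(r)=\min(1,(r/\alpha-1)_+)$. Note that $\varphi_\alpha(r)\le r_+^2/2$ and $\varphi_\alpha(2\alpha)=\alpha^2/6$. For $0\le s\le t$, set
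$$\Omega_{s,\alpha}(t)=\frac1{N^2}\sum_{i<j}\varphi_\alpha\big((t-s)w_{ij}(t)-y_{ij}(t)\big).$$
Also set
$$\Delta_{s,\alpha}(t)=\frac1{N^2}\sum_{\text{collisions}}(r-s)^2\sum_j\int\varphi''_\alpha\Big(\pm\big[(r-s)(v_j-z)-(x_j-x)\big]\Big)\kappa(z)\,\de z\ \ge0.$$
The outer sum runs over the collisions at times $r\in(s,t]$. If the collision involves the particles $l$ and $l+1$, at the place $x$, the inner sum runs over the integers $j$ not congruent to $l$ or $l+1$ modulo $N$. The sign is that of $j-l$.

\begin{lemma}\label{inversions}
For any solution,
\begin{multline}\label{omega}
\E\Omega_{s,\alpha}(t)+\E\Delta_{s,\alpha}(t)\le\frac{(t-s)^2}{2N^2}\,\E\sum_{\le t}w^2\\
+\sigma^2\,\E\int_s^t\frac{(r-s)^2}{N^2}\sum_{i<j}\varphi''_\alpha\big((r-s)w_{ij}-y_{ij}\big)\de r.
\end{multline}
Moreover, with a universal constant $C$,
\begin{equation}\label{third}
t^3\int_0^1|V(t)-\bar v(t)|^3\,\de m\le C\big(1+\Omega_{0,1}(t)\big).
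\end{equation}
\end{lemma}

\begin{proof}
Put $Y_i(r)=x_i(r)-(r-s)v_i(r)$. Then $\de Y_i=-(r-s)\,\de v_i$, and
$$\Omega_{s,\alpha}=N^{-2}\sum_{i<j}\varphi_\alpha(Y_i-Y_j)$$
is a $C^2$ function of $(Y_1,\dots,Y_N)$. It vanishes at time $s$. In It\^o's formula, the noise produces a local martingale and the last term of \eqref{omega}. At a collision of $l$ and $l+1$, three kinds of pairs are affected.

The pair $(l,l+1)$ contributes $0$ before the collision and at most $(r-s)^2w^2/2$ after it.

For $j\not\equiv l,l+1$, the two pairs formed by $j$ with $l$ and $l+1$ contribute the sum of the values of one convex function at $v_l$ and at $v_{l+1}$, because $x_l=x_{l+1}$. By \eqref{kappa}, this sum decreases by the corresponding term of $\Delta_{s,\alpha}$.

For $k\ge1$, consider the four pairs formed by $\{l,l+1\}$ with $\{l+kN,l+1+kN\}$. Their total contribution decreases, as is seen by applying \eqref{kappa} to each of the two blocks in turn.

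Localization and Fatou's lemma now give \eqref{omega}.

For \eqref{third}, fix $i\ne j$ in $\{1,\dots,N\}$. The successive indices $j'>i$ congruent to $j$ have $y_{ij'}\le1,2,3,\dots$ Hence their contribution to $N^2\Omega_{0,1}(t)$ is at least
$$\sum_{k\ge1}\varphi_1(tw_{ij}-k)\ge C^{-1}t^3(w_{ij})_+^3-C.$$
Sum over $i$ and $j$ and use Jensen's inequality.
\end{proof}

Among the indices $j'$ congruent to a given $j$, at most $1+h|w_{ij}|$ satisfy $0\le y_{ij'}\le hw_{ij}$. Therefore
\begin{equation}\label{count}
N^{-2}\,\#\{i<j:\ hw_{ij}\ge y_{ij}\}\le1+h\sqrt{2\Theta}.
\end{equation}
Under $(H)$, it follows from \eqref{omega} that $\E\Omega^N_{0,1}(t)$ is bounded in $N$, locally uniformly in $t$. The first term on the right of \eqref{omega} tends to $0$. The second one, due to the noise, is of order one, and we shall have to cancel it with $\Delta$.

\subsection{The limiting distribution is singular}

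Even without $\Delta$, inequality \eqref{omega} shows that close particles rarely have very different velocities. Define
$$n^N(t;h,a)=N^{-2}\,\#\{i<j:\ w_{ij}(t)-y_{ij}(t)/h\ge a\}.$$

\begin{lemma}\label{pairs}
Assume $(H)$ and let $T,a>0$. There is a constant $C$ such that, for $0<h\le1$ and $2h\le t\le T$,
$$\bar n(t;h,a):=\limsup_N\E\,n^N(t;h,a)\le Ch^2.$$
\end{lemma}

\begin{proof}
Apply \eqref{omega} with $s=t-h$ and $\alpha=ah$. A pair counted in $n^N(t;h,2a)$ contributes at least $a^2h^2/6$ to $N^2\Omega_{s,\alpha}(t)$. A pair for which $\varphi_\alpha''$ is nonzero at a time $r\in[s,t]$ is counted in $n^N(r;h,a)$. By \eqref{count}, $\E n^N$ is bounded, so that Fatou's lemma gives
$$\bar n(t;h,2a)\le\frac{6\sigma^2}{a^2}\int_{t-h}^t\bar n(r;h,a)\,\de r.$$
Use this inequality twice, starting from $a/4$.
\end{proof}

Fix $T>0$ and let $\nu^N=\de t\,\mu^N_t$. We regard $\nu^N$ and $D^N$ as measures on $[0,T]\times\T\times\R$. By \eqref{energy}, the triples $(\nu^N,D^N,\sup_{t\le T}\|V^N(t)\|)$ are tight, for the weak topology on the first component and the vague topology on the second. By Skorokhod's representation, along a subsequence we may assume that they converge almost surely. Call $\nu$ and $D$ the limits of the two measures. Passing to a further subsequence, we may also assume that $\sup_{t<T}|M^N_\psi(t)|\to0$ almost surely, for all $\psi$ in a countable subset of $C_c^\infty$ which is dense for the $C^2$ norm.

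\begin{lemma}\label{limit}
Almost surely, the following properties hold.
\begin{enumerate}
\item There are a countable set $J$ and probability measures $\mu_t$, $t\in(0,T)\setminus J$, such that $\nu=\de t\,\mu_t$, and $\mu^N_{t_N}\to\mu_t$ weakly whenever $t_N\to t\in(0,T)\setminus J$.
\item In the sense of distributions on $(0,T)\times\T\times\R$,
\begin{equation}\label{limiteq}
\partial_t\nu+v\partial_x\nu=\partial_v^2\Big(\frac{\sigma^2}2\nu-D\Big).
\end{equation}
\item The measure $\nu$ is singular with respect to Lebesgue measure.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $J$ be the set of times $t$ such that $D(\{t\}\times\T\times\R)>0$. For $t\notin J$, equation \eqref{kinetic} shows that
$$\lim_{\delta\to0}\limsup_N\sup_{|t'-t|\le\delta}|\mu^N_{t'}(\psi)-\mu^N_t(\psi)|=0.$$
The average of $\mu^N_{t'}(\psi)$ over $t'\in[t-\delta,t+\delta]$ converges as $N\to\infty$, and the measures $\mu^N_{t'}$ have bounded second moments. The first property follows. The second is the limit of \eqref{kinetic}.

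For the third, fix $a>0$ and $t_0>0$, and let $h$ be small. Consider the open set
$$O_h=\{(x,v,x',v'):\ 0<x'-x<ah,\ v'-v>2a\}.$$
We have $\mu^N_t\otimes\mu^N_t(O_h)\le n^N(t;h,a)$. Lemma~\ref{pairs} and Fatou's lemma give
$$\E\int_{t_0}^T\mu_t\otimes\mu_t(O_h)\,\de t\le Ch^2.$$
Let $f_t$ be the density of the absolutely continuous part of $\mu_t$. For $q\in\R$, put
$$\rho_-(x)=1\wedge\int_{v<q}f_t\,\de v,\qquad\rho_+(x)=1\wedge\int_{v>q+2a}f_t\,\de v.$$
Translations are continuous in $L^1(\T)$, so that
$$\liminf_{h\to0}\frac{\mu_t\otimes\mu_t(O_h)}{ah}\ge\int_\T\rho_-\rho_+\,\de x.$$
Hence, almost surely and for almost every $t$, we have $\rho_-\rho_+=0$ almost everywhere, for all rational $q$ and $a>0$. A nonzero function in $L^1(\R)$ has mass on both sides of some interval $[q,q+2a]$. Thus $f_t=0$, and $\nu$ is singular.
\end{proof}

\subsection{Singular measures and the Kolmogorov operator}

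The next lemma says that a distribution can remain singular under the noise only if the dissipation cancels the noise everywhere.

\begin{lemma}\label{rigidity}
Let $\nu$ and $D$ be nonnegative Radon measures on an open subset of $\R^3$, which satisfy \eqref{limiteq}. If $\nu$ is singular with respect to Lebesgue measure, then
$$D\ge\frac{\sigma^2}2\,\nu.$$
\end{lemma}

We use the Galilean group law and the dilations
$$(t,x,v)\circ(t',x',v')=(t+t',\,x+x'+t'v,\,v+v'),\qquad\delta_r(t,x,v)=(r^2t,r^3x,rv).$$
Lebesgue measure is invariant under left and right translations and under inversion, and the homogeneous dimension is $6$. The vector fields $\partial_t+v\partial_x$ and $\partial_v$ are left invariant. Convolution is defined by $f*k(z)=\int f(y)k(y^{-1}\circ z)\,\de y$.

We need the following classical result (\cite[Chapter 6]{FS}, or \cite[I.5 and XIII.5]{Stein}). If $k$ is a distribution which is smooth away from the origin and homogeneous of degree $-6$, then there is a constant $C$ such that
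\begin{equation}\label{weak}
\big|\{|f*k|>s\}\big|\le C\|f\|_{L^1}/s\qquad\text{for all }f\in C_c^\infty(\R^3),\ s>0.
\end{equation}

\begin{proof}[Proof of Lemma~\ref{rigidity}]
Write $\pi=\frac{\sigma^2}2\nu-D=g\nu-D^s$, where $D^s\ge0$ is singular with respect to $\nu$. We have to show that $g\le0$, $\nu$-almost everywhere. Suppose not, and pick $g_0>0$ in the essential range of $g$. Let $L=\partial_t+v\partial_x-g_0\partial_v^2$, so that $L\nu=\partial_v^2(\pi-g_0\nu)$.

We first find a cell in which $\pi$ is close to $g_0\nu$. Fix $k\ge1$ and put $\omega=\nu+k|\pi-g_0\nu|$. By inner regularity, there is a compact set $K$ with $\nu(K)>0$ and $D^s(K)=0$, on which $|g-g_0|\le1/(2k)$. By outer regularity, there is an open set $U\supset K$ with $\omega(U)\le2\nu(K)$. Let $Q_1=[-1,1]^3$ and $Q_2=(-2,2)^3$. Let $A$ be the set of points $z$ such that $z\circ\delta_rQ_1$ meets $K$. For $r$ small, $z\circ\delta_rQ_2\subset U$ for all $z\in A$. Fubini's theorem gives
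$$\int_A\nu(z\circ\delta_rQ_1)\,\de z\ge\nu(K)\,|\delta_rQ_1|,\qquad\int_A\omega(z\circ\delta_rQ_2)\,\de z\le16\,\nu(K)\,|\delta_rQ_1|.$$
So there is a point $z$ with $\omega(z\circ\delta_rQ_2)<17\,\nu(z\circ\delta_rQ_1)$. Pull back the measures by $y\mapsto z\circ\delta_ry$ and normalize. Both $L$ and $\partial_v^2$ are left invariant and homogeneous of degree $2$. We thus obtain a singular measure $\nu_k\ge0$ and a signed measure $\pi_k$ on $Q_2$ such that
$$L\nu_k=\partial_v^2\pi_k,\qquad\nu_k(Q_1)=1,\qquad\nu_k(Q_2)\le17,\qquad|\pi_k|(Q_2)\le17/k.$$

Next we regularize. Fix $\chi\in C_c^\infty(Q_2)$ with $0\le\chi\le1$ and $\chi=1$ near $Q_1$. Convolve $\nu_k$ and $\pi_k$ on the left with a mollifier. This is an average of left translations, so the equation is preserved near the support of $\chi$. As the width of the mollifier goes to $0$, the regularization of $\nu_k$ tends to $0$ in measure. Indeed, up to an arbitrarily small mass, $\nu_k$ is carried by a compact null set. Choosing the widths small enough, we get smooth functions $f_k\ge0$ and $h_k$ near the support of $\chi$, such that $Lf_k=\partial_v^2h_k$, $\|f_k\|_{L^1}\le17$, $\|h_k\|_{L^1}\to0$, and
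\begin{equation}\label{contra}
\chi f_k\to0\text{ in measure},\qquad\int\chi f_k\ge1.
\end{equation}
By the Leibniz rule,
$$L(\chi f_k)=\partial_v^2(\chi h_k)+\partial_va_k+b_k,$$
where $a_k$ and $b_k$ are bounded in $L^1$ and vanish outside the support of $\chi$.

Let $\Gamma$ be the fundamental solution of $L$, that is Kolmogorov's transition density from the origin, extended by $0$ for $t\le0$. It is smooth away from the origin and homogeneous of degree $-4$. We have $\psi=(L\psi)*\Gamma$ for $\psi\in C_c^\infty$. Moreover $(\partial_v\psi)*\Gamma=\psi*\tilde\partial\Gamma$, where $\tilde\partial=\partial_v+t\partial_x$ lowers the degree by one. Hence
$$\chi f_k=F_k+G_k,\qquad F_k=(\chi h_k)*\tilde\partial^2\Gamma,\qquad G_k=a_k*\tilde\partial\Gamma+b_k*\Gamma.$$
Since $\chi h_k\to0$ in $L^1$, the sequence $F_k$ tends to $0$ in the sense of distributions. By \eqref{weak}, it also tends to $0$ in measure. Then $G_k\to0$ in measure, by \eqref{contra}.

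The kernels $\Gamma$ and $\tilde\partial\Gamma$, of degrees $-4$ and $-5$, are locally integrable. Approximating them in $L^1_{\rm loc}$ by smooth kernels, we see that $(G_k)$ is relatively compact in $L^1_{\rm loc}$. Therefore $G_k\to0$ in $L^1_{\rm loc}$. It follows that $\chi f_k\to0$ in the sense of distributions, which contradicts \eqref{contra}.
\end{proof}

\subsection{Proof of Proposition~\ref{oleinik}}

\subsubsection*{The dissipation cancels the noise}

Fix $t,\alpha>0$ and $T>t$. We claim that
\begin{equation}\label{omegazero}
\E\Omega^N_{0,\alpha}(t)\longrightarrow0.
\end{equation}
It is enough to prove this along the subsequences considered in Lemma~\ref{limit}. Put $a=\alpha/(2t)$, let $h$ be small, and put $\ell=ah$. Choose a continuous function $\theta$ with values in $[0,1]$ and compact support in $(0,\infty)$, equal to $1$ on $[\ell,1/\ell]$. Define
$$G^N(r,x,z)=\frac{r^2}N\sum_{j\in\Z}\theta(|x_j-x|)\,\varphi''_\alpha\Big(\sgn(x_j-x)\big[r(v_j-z)-(x_j-x)\big]\Big),$$
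where $x_j,v_j$ are taken at time $r$. This is the integral against $\mu^N_r$ of a bounded continuous kernel which does not depend on $N$. Let $G$ be the integral of the same kernel against $\mu_r$.

At a collision, the images of the two colliding particles contribute $O(1/N)$ to $G^N$. The other terms are bounded by those of $\Delta$. Thus
$$\E\Delta^N_{0,\alpha}(t)\ge\E\int_{0<r<t}G^N\de D^N-O(1/N).$$
On the other hand, each pair appears twice in $\mu^N_r(G^N)$, so that
$$\frac{r^2}{N^2}\sum_{i<j}\theta(y_{ij})\,\varphi''_\alpha(rw_{ij}-y_{ij})=\frac12\,\mu^N_r\big(G^N(r,\cdot)\big).$$
Inequality \eqref{omega} therefore gives
$$\E\Omega^N_{0,\alpha}(t)\le o(1)+\E Z_N+\sigma^2t^2R_N,$$
where
\begin{align*}
Z_N&=\frac{\sigma^2}2\int_{0<r<t}G^N\de\nu^N-\int_{0<r<t}G^N\de D^N,\\
R_N&=\E\int_0^t\frac1{N^2}\sum_{i<j}(1-\theta(y_{ij}))\,\varphi''_\alpha(rw_{ij}-y_{ij})\,\de r.
\end{align*}

By Lemma~\ref{limit} and bounded convergence, $\int G^N\de\nu^N\to\int G\,\de\nu$. The same lemma shows that $G^N(\zeta_N)\to G(\zeta)$ whenever $\zeta_N\to\zeta$ and the time coordinate of $\zeta$ is not in $J$. Let $G_M$ be the lower semicontinuous envelope of $\inf_{N\ge M}G^N$. These functions are nonnegative and increase to $G$ outside the times in $J$. Vague convergence and monotone convergence give the first inequality in
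$$\liminf_N\int_{0<r<t}G^N\de D^N\ \ge\int_{0<r<t,\ r\notin J}G\,\de D\ \ge\ \frac{\sigma^2}2\int_{0<r<t}G\,\de\nu.$$
The second one comes from Lemmas~\ref{limit} and~\ref{rigidity}, as $\nu$ does not charge the times in $J$. So $\limsup Z_N\le0$ almost surely. Since $Z_N$ is bounded above by a constant, $\limsup\E Z_N\le0$.

It remains to bound $R_N$. A pair which contributes to it has $w_{ij}>2a$, and either $y_{ij}<\ell$ or $y_{ij}>1/\ell$. In the first case it is counted in $n^N(r;h,a)$. By Lemma~\ref{pairs} for $r\ge2h$ and by \eqref{count} for $r<2h$, such pairs contribute $O(h)$ to $\limsup R_N$. In the second case $tw_{ij}>1/\ell$, so the number of images of $j$ involved is at most $1+tw_{ij}\le2\ell t^2w_{ij}^2$. By \eqref{energy}, such pairs also contribute $O(h)$. Letting $h\to0$, we get \eqref{omegazero}.

\subsubsection*{From inversions to monotonicity}

Put $Y^N=X^N(t)-tV^N(t)$. Then
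$$\Omega^N_{0,\alpha}(t)=\int_0^1\de m\int_m^\infty\de m'\ \varphi_\alpha\big(Y^N(m)-Y^N(m')\big).$$
By \eqref{omegazero}, any subsequence has a further subsequence along which, almost surely, this tends to $0$ for all $\alpha=1,\frac12,\frac13,\dots$ Fix such a realization. By \eqref{third}, the functions $Y^N-\la Y^N,1\ra$ are bounded in $L^3(0,1)$. Let $(\eta_m)$ be the Young measure of a subsequence of them. By lower semicontinuity,
$$\sup\operatorname{supp}\eta_m\le\inf\operatorname{supp}\eta_{m'}\qquad\text{for almost all }m<m'.$$
In particular, a given rational number lies strictly between the extreme points of the support of $\eta_m$ only for a null set of $m$. So $\eta_m$ is a Dirac mass for almost every $m$, and the subsequence converges in $L^2(0,1)$ to an element of $\K$.

Since $\K$ is invariant under the addition of constants, this proves that $\dist(Y^N,\K)\to0$ in probability. Finally $\dist(Y^N,\K)\le t\sqrt{\Theta^N(t)}$, which has a bounded third moment by \eqref{third}. The proposition follows.\qed

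\section{The macroscopic gas}\label{sec4}

\subsection{Freezing, sticky motion and temperature}

We can now state our main results. In each of them, the solutions are arbitrary and $\sigma>0$ is fixed.

\begin{theorem}\label{th1}
Suppose that $u_N\to0$ and that the particles start at rest, from arbitrary deterministic positions. The following are equivalent:
\begin{itemize}
\item[(i)] $N(1-c_N)\to\infty$;
\item[(ii)] for every $t>0$, the mean temperature $e^N(t)$ tends to $0$.
\end{itemize}
If $x_1(0)=\dots=x_N(0)=0$, they are also equivalent to
\begin{itemize}
\item[(iii)] for every $t>0$, $\ \frac1N\sum_{i=1}^N\E x_i(t)^2\to0$.
\end{itemize}
\end{theorem}

For $X_0\in\K$ and $V_0\in L^2(0,1)$, let $X(t)$ be the projection of $X_0+tV_0$ on $\K$ in $L^2(0,1)$. This is the periodic form of the classical formula for sticky particles, that is for the entropy solution of pressureless gas dynamics \cite{BG,NS}.

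\begin{theorem}\label{th2}
Assume $(H)$. Suppose that, in probability, $X^N(0)\to X_0$ strongly and $V^N(0)\to V_0$ weakly in $L^2(0,1)$, with $X_0$ and $V_0$ deterministic. Suppose also that $X_0$ is strictly increasing, or else that $\E\|V^N(0)\|^2\to0$. Then for every $T>0$, in probability,
$$\sup_{t\le T}\|X^N(t)-X(t)\|\longrightarrow0,\qquad\int_0^T\|V^N(t)-\partial_tX(t)\|^2\,\de t\longrightarrow0.$$
\end{theorem}

The last theorem concerns the long-time temperature, which we measure by
$$e^-_N=\liminf_{t\to\infty}\frac1t\int_0^te^N(s)\,\de s\ \le\ e^+_N=\limsup_{t\to\infty}e^N(t).$$

\begin{theorem}\label{th3}
For any $N\ge2$, any $c$ and $u$, and any solution,
\begin{equation}\label{lower}
(e_N^-)^3\ \ge\ \frac{\sigma^4}{N^2}\,\max\left(\frac1{768\,(1-c)^2},\ \frac{\lfloor\log_2N\rfloor}{512\,\pi^2}\right).
\end{equation}
If $u_N\to0$, then $e_N^+\to0$ if and only if $N(1-c_N)\to\infty$.
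\end{theorem}

Some comments are in order. Theorem~\ref{th1} is the many-body counterpart of the resurrection of \cite{J2}. The value $\exp(-\pi/\sqrt3)$ plays no role in it, and the relevant parameter is $N(1-c)$.

Theorem~\ref{th2} holds past the formation of shocks, and does not require the initial data to be cold. For instance, it applies to independent particles whose common law has finite energy and no atom in space. Then $X_0$ is the quantile function of the positions, and $V_0$ is the local mean velocity. As the velocities converge strongly, the energy supplied by the noise is entirely dissipated in the limit. Our proof uses compactness and gives no rate.

Theorem~\ref{th3} is best read at unit density. Multiply lengths by $N$, times by $N^{2/3}$ and velocities by $N^{1/3}$. This preserves $\sigma$ and $c$ and gives the following.

\begin{corollary}\label{cor}
Fix $c\in[0,1)$ and $u\ge0$, and consider $N$ particles on a circle of length $N$. Whatever the initial conditions of finite energy, the long-time temperatures satisfy
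$$\Big(\frac{\sigma^4\lfloor\log_2N\rfloor}{512\,\pi^2}\Big)^{1/3}\le e_N^-\le e_N^+=o(N^{2/3}).$$
\end{corollary}

These bounds apply in particular to any state of finite temperature which is stationary in the frame of the center of mass. The first term in \eqref{lower} shows that the kinetic prediction $(\sigma^2/(1-c))^{2/3}$ is always a lower bound, up to a constant. The second shows that it fails in the thermodynamic limit, for every $c$. As in the Mermin--Wagner theorem, the divergence comes from the long wavelengths.

\subsection{The sticky limit}

We prove Theorem~\ref{th2}. We write $X^N$ for the particle system and $X$ for the limit, but drop the superscript on the auxiliary quantities. Let $P(t,\cdot)\ge0$ be the periodic piecewise linear function with $P(t,i/N)=p_i(t)/N$. It is nondecreasing in $t$, its integral is $\bar p(t)$, and
\begin{equation}\label{VP}
V^N(t)=V^N(0)+\sigma B(t)-\partial_mP(t).
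\end{equation}
By \eqref{energy}, the variable $M=\sup_{t\le T}\max(\|V^N(t)\|,\|\partial_mP(t)\|)$ has a second moment bounded in $N$. Also, $\la B(t),\psi\ra$ is a martingale with bracket at most $t\|\psi\|^2/N$, so $B$ tends weakly to $0$.

If $q\in H^1(\T)$ and $Y(m)-m$ is periodic and square integrable, set
$$[q,Y]=\la q,1\ra-\la q',Y-m\ra.$$
For $Y\in\K$ this is the integral of $q$ against the probability measure $\de Y$ on $\T$. Hence, for $q\ge0$ and any $Y$,
\begin{equation}\label{bracket}
[q,Y]\ge-\|q'\|\,\dist(Y,\K).
\end{equation}

\subsubsection*{No impulse is transmitted across an open gap}

For $s\le t$, define
$$I_s(t)=[P(t)-P(s),X^N(t)]=\frac1N\sum_{i=1}^N\big(p_i(t)-p_i(s)\big)\big(x_{i+1}(t)-x_i(t)\big)\ge0.$$
We claim that $I_0(t)\to0$ in probability. Since $p_i$ increases only when $x_i=x_{i+1}$, the function $I_s$ is absolutely continuous, with
$$I_s'(t)=\frac1N\sum_{i=1}^N\big(p_i(t)-p_i(s)\big)\big(v_{i+1}(t)-v_i(t)\big).$$
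In particular $I_0'=-\la\partial_mP,V^N\ra$, so that $I_0(s)\le sM^2$. With $Y^N=X^N-tV^N$, we also get from \eqref{bracket}
$$tI_s'(t)=I_s(t)-[P(t)-P(s),Y^N(t)]\le I_s(t)+2M\dist(Y^N(t),\K).$$
Therefore, for $s>0$,
$$\frac{I_s(t)}t\le2M\int_s^t\frac{\dist(Y^N(r),\K)}{r^2}\,\de r.$$
This tends to $0$ in probability, by Proposition~\ref{oleinik} and dominated convergence.

Now $I_0(t)\le I_s(t)+\max_mP(s,m)$. So it is enough to show that $\max_mP(s,m)$ tends to $0$ in probability when $N\to\infty$ and then $s\to0$.

Suppose first that $\E\|V^N(0)\|^2\to0$. We have $\min_mP(s,m)\le I_0(s)$, and \eqref{VP} gives
$$\max_mP(s,m)\le sM^2+\|V^N(s)\|+\|V^N(0)\|+\sigma\|B(s)\|.$$
The right-hand side is small by \eqref{energy}.

Suppose next that $X_0$ is strictly increasing. We have
$$[P(s),X_0]\le I_0(s)+M\|X^N(s)-X_0\|\le2sM^2+M\|X^N(0)-X_0\|,$$
which is small. If $\max_mP(s,m)\ge\beta$ and $M\le M_0$, then $P(s,\cdot)\ge\beta/2$ on an interval of length $1\wedge(\beta/2M_0)^2$. The measure $\de X_0$ of such an interval is bounded below by a positive constant, and so is $[P(s),X_0]$. This proves the claim.

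\subsubsection*{Convergence of positions and velocities}

Fix $t\le T$. Put $F=X_0+tV_0$ and $F^N=X^N(0)+tV^N(0)+\sigma\int_0^tB$. By \eqref{VP}, $X^N(t)=F^N-\partial_mR$, where $R=\int_0^tP$ satisfies $0\le R\le tP(t)$. Hence
$$\la F^N-X^N(t),\,X(t)-X^N(t)\ra=[R,X^N(t)]-[R,X(t)]\le tI_0(t).$$
Since $X(t)$ is the projection of $F$ on $\K$, we also have $\la F-X(t),X^N(t)-X(t)\ra\le0$. Adding the two inequalities,
$$\|X^N(t)-X(t)\|^2\le tI_0(t)+\la F^N-F,\,X^N(t)-X(t)\ra.$$
The functions $F^N-F$ are bounded in $L^2$ and tend weakly to $0$, in probability. The functions $X^N(t)-X(t)$ have variation at most $2$ on $(0,1)$ and tight means, so they are tight in $L^2$. Thus the right-hand side tends to $0$ in probability. The convergence is uniform in $t\le T$, because $X^N$ is $M$-Lipschitz and $X$ is $\|V_0\|$-Lipschitz in time.

We turn to the velocities. For $\psi$ smooth and periodic, \eqref{VP} gives
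$$\la V^N(t),\psi\ra=\la V^N(0),\psi\ra+\sigma\la B(t),\psi\ra+\la P(t),\psi'\ra.$$
The middle term tends to $0$ uniformly. The last one has variation at most $\|\psi'\|_\infty\bar p(T)$ on $[0,T]$, which is tight by \eqref{virial}. So $\la V^N,\psi\ra$ is tight in $L^2(0,T)$. Its primitive converges to $\la X(t)-X_0,\psi\ra$, hence it converges to $\la\partial_tX,\psi\ra$ in $L^2(0,T)$.

It remains to control the high frequencies. By Proposition~\ref{oleinik}, $V^N(t)=(X^N(t)-Y^N(t))/t$ is within $o(1)$ of a function whose variation on $(0,1)$ is at most $2/t$. So for $s>0$, the Fourier modes of order greater than $k$ contribute at most $C_{s,T}/k+o(1)$ to $\int_s^T\|V^N\|^2$. Finally $\int_0^s\|V^N\|^2\le sM^2$. This proves Theorem~\ref{th2}.\qed

\subsection{The gas started at rest}

The necessity of the condition $\lambda_N\to\infty$ comes from the following inequality.

\begin{lemma}\label{heating}
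For any solution and any $a,t>0$,
$$\frac{\sigma^2}{4a}\Big(t-\frac3{2a^2}\int_0^te(s)\,\de s\Big)\le\sqrt{e(t)}+2\lambda\,\E\bar p(t).$$
\end{lemma}

\begin{proof}
Let $S(v)=\sqrt{a^2+v^2}$. It satisfies
$$a\le S(v)\le a+|v|,\qquad S''(v)\ge\frac1a\Big(1-\frac{3v^2}{2a^2}\Big)_+,\qquad\int_\R S''=2.$$
Apply It\^o's formula to $\frac1N\sum_iS(v_i-\bar v)$. Its expectation increases by at most $\sqrt{e(t)}$ between times $0$ and $t$. The bracket of $v_i-\bar v$ grows at rate $\sigma^2(1-1/N)\ge\sigma^2/2$, so the It\^o term is at least the left-hand side of the lemma. By \eqref{kappa}, a collision removes at most $2\|\kappa\|_\infty/N\le(1-c)w/N$. By \eqref{sumw}, all collisions together remove at most $2\lambda\bar p(t)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th1}]
Here $e^N(t)\le\sigma^2t$. By \eqref{growth}, we also have $e^N(t)\le\delta^{-1}\int_{t-\delta}^te^N+\sigma^2\delta$ for $0<\delta<t$. So (ii) is equivalent to $\int_0^Te^N\to0$ for every $T$.

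Assume (i). After a translation and along a subsequence, $X^N(0)$ converges in $L^2$, by Helly's theorem. Theorem~\ref{th2} applies with $V_0=0$ and shows that $\int_0^T\Theta^N\to0$ in probability. By \eqref{third}, $\E\Theta^N(t)^{3/2}\le Ct^{-3}$ on $(0,T]$. Together with $e^N(t)\le\sigma^2t$, this gives $\int_0^Te^N\to0$, hence (ii).

Assume (ii). Then $\E\bar p^N(t)\to0$ by \eqref{virial}. If $\lambda_N$ were bounded along a subsequence, Lemma~\ref{heating} would give $\sigma^2t/(4a)\le0$. So (i) holds.

Suppose now that all the particles start from $0$. Since $\E\|V^N(t)\|^2=e^N(t)+\sigma^2t/N$, (ii) implies (iii). Conversely, assume (iii). Collisions conserve $\sum_i\sin(2\pi x_i)v_i$, so that
$$\E\la\sin(2\pi X^N(t)),V^N(t)\ra=2\pi\,\E\int_0^t\la\cos(2\pi X^N),(V^N)^2\ra\,\de s.$$
The left-hand side tends to $0$. By It\^o's formula and \eqref{kappa}, $\E\int_0^1V^N(s)^4\,\de m\le3\sigma^4s^2$. The Cauchy--Schwarz inequality and (iii) then allow us to replace the cosine by $1$, with an error tending to $0$. Hence $\int_0^te^N\to0$, and (ii) holds.
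\end{proof}

\subsection{The long-time temperature}

We finally prove Theorem~\ref{th3}.

\subsubsection*{The lower bounds}

Write $\bar e=e_N^-$, which we may assume finite. Choose $t_k\to\infty$ such that $t_k^{-1}\int_0^{t_k}e\to\bar e$. By \eqref{growth}, $\sqrt{e(t_k)}=o(t_k)$. So \eqref{virial} gives
\begin{equation}\label{pressure}
\limsup_k\ \E\bar p(t_k)/t_k\le\bar e.
\end{equation}
Lemma~\ref{heating} then yields, for every $a>0$,
$$\frac{\sigma^2}{4a}\Big(1-\frac{3\bar e}{2a^2}\Big)\le2\lambda\bar e.$$
Thus $\bar e>0$, and the choice $a^2=3\bar e$ gives $\bar e^3\ge\sigma^4/(768\lambda^2)$. This is the first bound in \eqref{lower}.

For the second, we show that every dyadic scale carries some energy. Put $q=\lfloor\log_2N\rfloor$. For $n\in\{1,2,4,\dots,2^{q-1}\}$ and $i\in\Z$, consider the Haar coefficient
$$H_{i,n}=\sum_{j=i+1}^{i+n}v_j-\sum_{j=i+n+1}^{i+2n}v_j.$$
Fix $i$. The linear forms $H_{i+2nl,\,n}$, for all these $n$ and $0\le l<2^q/(2n)$, are mutually orthogonal and vanish on constants. Their squared norms are $2n$. Bessel's inequality, averaged over $i$, gives
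$$\sum_n\frac1N\sum_{i=1}^N\Big(\frac{H_{i,n}}n\Big)^2\le\frac{4N}{2^q}\,\Theta\le8\,\Theta.$$
Passing to a subsequence of $(t_k)$, we may therefore define $h_n\ge0$ by
$$h_n^2=\lim_k\frac1{t_k}\int_0^{t_k}\frac1N\sum_{i=1}^N\E\Big(\frac{H_{i,n}(r)}n\Big)^2\de r,\qquad\text{and we have}\quad\sum_nh_n^2\le8\bar e.$$

Let $s>0$. The increment of $H_{i,n}$ over $[r,r+s]$ is the sum of two terms. One is a centered Gaussian variable of variance $2n\sigma^2s$. The other is the increment of $p_i-2p_{i+n}+p_{i+2n}$, because the impulses inside each block cancel. Take absolute values and expectations, and average over $i$. As the $p_i$ are nondecreasing, we get
$$2\sigma\sqrt{\frac{ns}\pi}\le\frac1N\sum_{i=1}^N\E\big(|H_{i,n}(r)|+|H_{i,n}(r+s)|\big)+4N\,\E\big(\bar p(r+s)-\bar p(r)\big).$$
Now average over $r\in[0,t_k-s]$. The integral of $\bar p(r+s)-\bar p(r)$ is at most $s\bar p(t_k)$. By \eqref{pressure} and the Cauchy--Schwarz inequality, letting $k\to\infty$ gives
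$$2\sigma\sqrt{ns/\pi}\le2nh_n+4N\bar e\,s.$$
Optimizing in $s$, we obtain
$$h_n\ge\frac{\sigma^2}{8\pi N\bar e},$$
whatever $n$. There are $q$ values of $n$, so $q\sigma^4/(64\pi^2N^2\bar e^2)\le8\bar e$. This is the second bound in \eqref{lower}.

\subsubsection*{The upper bound}

By \eqref{lower}, $e_N^+\to0$ implies $\lambda_N\to\infty$. Conversely, suppose that $\lambda_N\to\infty$ and $u_N\to0$. We may assume $\lambda_N\ge1$ and $u_N\le1$.

A solution observed from time $r$ onwards, in the frame moving at the constant velocity $\bar v(r)$, is again a solution. Its initial energy is $e(r)$. For this solution, \eqref{omega}, \eqref{count} and Lemma~\ref{balance} give $\E\Omega_{0,1}(1)\le C(1+e(r))$, where $C$ depends only on $\sigma$. By \eqref{third} and Jensen's inequality,
$$e(r+1)\le C\big(1+e(r)\big)^{2/3}.$$
Iterating and using \eqref{growth}, we find $e_N^+\le C_0$, with $C_0$ independent of $N$ and of the initial condition.

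Fix $\tau>0$. For each $N$, choose a time $r_N$ such that
$$e^N(r_N)\le C_0+1,\qquad e^N(r_N+\tau)\ge e_N^+-1/N.$$
The solutions observed from time $r_N$ as above satisfy $(H)$. Every element of $\K$ oscillates by at most $1$ on $(0,1)$, so for these solutions
$$\tau\sqrt{\Theta^N(\tau)}\le2+\dist\big(X^N(\tau)-\tau V^N(\tau),\K\big).$$
Proposition~\ref{oleinik} gives $\limsup_Ne_N^+\le4/\tau^2$. As $\tau$ is arbitrary, $e_N^+\to0$, and Theorem~\ref{th3} is proved.\qed

\end{document}
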